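\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Ran}{\R_{\mathrm{an}}}
\newcommand{\Ralg}{\R_{\mathrm{alg}}}
\newcommand{\sR}{{}^*\R}
\newcommand{\Per}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\st}{st}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{example}[lem]{Example}

\title{Hilbert's third problem on o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that volume is the only invariant of globally subanalytic sets of finite volume under cutting and volume-preserving subanalytic maps, in every dimension and uniformly in parameters. The same holds for plane semialgebraic sets and maps over the real algebraic numbers. We also show that, in every dimension, formal periods classify bounded semialgebraic sets up to such maps and products with cubes.
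\end{abstract}

\section{Introduction}

Fix an o-minimal field $K$. Call two definable subsets of $K^n$ \emph{equidecomposable} if, after discarding sets of dimension less than $n$, a definable diffeomorphism with Jacobian $\pm1$ carries one onto the other. The analogue of Hilbert's third problem asks whether this relation has any invariant besides volume. We give three answers.
\begin{itemize}
\item If two globally subanalytic families of subsets of $\R^n$ have the same finite volume for every value of the parameters, then they are equidecomposable by a globally subanalytic family of maps (Theorem~\ref{thm:an}). This classifies the bounded definable sets in every model of the theory of $\Ran$.
\item Over the field $\Ralg$ of real algebraic numbers, two plane semialgebraic sets with the same finite area are equidecomposable (Theorem~\ref{thm:plane}).
\item Two bounded semialgebraic subsets of $\R^n$ become equidecomposable after multiplication by a cube if and only if their volumes agree as formal periods (Theorem~\ref{thm:periods}). Consequently, the elementary, geometric and formal versions of the Kontsevich--Zagier conjecture are equivalent (Corollary~\ref{cor:KZ}).
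\end{itemize}
We do not prove that conjecture, and we do not know whether the cube can always be omitted in the third statement.

Our point of departure is the Hausdorff measure of Fornasiero and Vasquez Rifo \cite{FV}, built on \cite{BO}. It has real values and vanishes on infinitesimal sets. Finer measures appear in \cite{MS} and \cite{Ka}, and the semigroup through which all invariant measures factor is considered in \cite[\S5]{HPP}. That subanalytic volumes are polynomials in subanalytic functions and their logarithms is proved in \cite{CLR}; see also \cite{CM}. The closest precedents for Theorem~\ref{thm:an} are the $p$-adic theorem of Cluckers and Halupczok \cite{CH}, in the spirit of \cite{HK}, and Ayoub's relative version of the period conjecture \cite{Ay}. Both allow subtraction and auxiliary variables, whereas we obtain a map between the given sets. For polytopes and piecewise linear maps, see \cite{HP}.

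The geometric version of the conjecture of \cite{KZ} was proposed by Cresson and Viu-Sos \cite{CV}, following \cite{V}. Huber and W\"ustholz \cite{HW} determined the linear relations among periods of curves in cohomological terms, and in \S\ref{sec:plane} we follow their use of generalized Jacobians and of the analytic subgroup theorem. The equivalence of the elementary and formal conjectures is asserted without proof in \cite[\S4.1]{KZ}; see \cite[\S13.1]{HM} for a discussion, and \cite{Ay2} for a related presentation of formal periods by integrals over cubes.

In the subanalytic case it is tempting to compute both volumes and read each step as a geometric operation. This gives only
\begin{equation}\label{eq:naive}
X\sqcup Z\sim Y\sqcup Z
\end{equation}
for some auxiliary set $Z$. Zylev's classical cancellation argument (see \cite{Sah}) requires that finitely many copies of $X$ cover $Z$, which may fail in a non-archimedean field. We therefore carry out the computation using only sets dominated by the given ones (\S\ref{sec:boxes}). It ends with ``logarithmic boxes''. These are definably compact groups, and their homogeneity allows us to cancel $Z$ (\S\ref{sec:an}).

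\section{Equidecomposability on o-minimal structures}\label{sec:semigroup}

For o-minimality we refer to \cite{vdD}. ``Subanalytic'' will mean definable in $\Ran$. Let $\sR$ be a $(2^{\aleph_0})^+$-saturated nonstandard extension of $\R$. Throughout, $K$ is one of the following:
\begin{itemize}
\item[(an)] an elementary substructure of ${}^*\Ran$ containing $\R$;
\item[(sa)] a real closed subfield of $\R$, with no further structure.
\end{itemize}
The volume $\vol X$ of a definable set is the Lebesgue measure of its extension to $\sR$ or $\R$, respectively. We call $X$ \emph{summable} if $\vol X\neq+\infty$; in case (an) the volume may still be an infinite hyperreal. A definable function $f$ is summable if $\int|f|\ne+\infty$. Functions are extended by $0$ outside their domains.

\begin{dfn}
Let $X,Y$ be finite disjoint unions of summable subsets of $K^n$. We write $X\sim Y$ if there are definable open sets $X'\subseteq X$ and $Y'\subseteq Y$, with complements of dimension less than $n$, and a definable $\mathcal C^1$ diffeomorphism $X'\to Y'$ with Jacobian $\pm1$.

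The classes $[X]$ form a commutative monoid $S_n$ under disjoint union. Let $V_n$ be its Grothendieck group. An element $\lambda\in K_{\ge0}$ acts on $S_n$ by rescaling the last coordinate, and $\iota[X]:=[X\times(0,1)]$ defines a homomorphism $S_n\to S_{n+1}$.

For $a,b\in S_n$, we write $a\le b$ if $a+c=b$ for some $c$, and $a\preceq b$ if $a\le Nb$ for some $N\in\mathbb N$.
\end{dfn}

Volume is well defined and additive on $S_n$. Notice that if $[X]\le b_1+\dots+b_r$, then $X$ has a definable partition into sets $X_i$ with $[X_i]\le b_i$. Sets of smaller dimension will be discarded without mention.

For a summable $f\colon K^d\to K_{\geq0}$, let $[f]\in S_{d+1}$ be the class of $\{(x,y):0<y<f(x)\}$. Thus $[1_X]=\iota[X]$.

\begin{lem}\label{lem:rules}
Let $f,g\colon K^d\to K_{\geq0}$ be summable.
\begin{enumerate}
\item[i)] $[f+g]=[f]+[g]$ and $[\lambda f]=\lambda[f]$. Every element of $S_{d+1}$ is of the form $[f]$.
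\item[ii)] If $\phi$ is a definable diffeomorphism onto an open set outside which $f=0$, then $[f]=[\,|\det D\phi|\,f\circ\phi\,]$.
\item[iii)] If $f=\partial F/\partial x_i$ on $\{f>0\}$ for some definable $F$, then $[f]\in\iota(S_d)$.
\end{enumerate}
\end{lem}
\begin{proof}
For i), decompose into cells and translate them vertically. For ii), use the map $(x,y)\mapsto(\phi(x),y/|\det D\phi(x)|)$. For iii), we may assume $i=d$ and write $x=(x',x_d)$. On each open cell where $F$ is $\mathcal C^1$ and $f>0$, the map $\Phi(x):=(x',F(x))$ is injective with Jacobian $f$. Now apply ii).
\end{proof}

\begin{rem}\label{rem:NL}
For summable $f$ of arbitrary sign, $[f]:=[f^+]-[f^-]\in V_{d+1}$ is linear in $f$. Let $F$ be definable on an open cell $\{\alpha(x')<x_d<\beta(x')\}$. Assume that $F$ is $\mathcal C^1$ in $x_d$, with limits in $K$ at both ends, and that $\partial F/\partial x_d$ is summable.

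Partition the cell into pieces $A$ on which $\partial F/\partial x_d$ has constant sign $\epsilon_A$, and on which $\Phi=(x',F)$ is injective if $\epsilon_A\neq0$. Then
\begin{equation}\label{eq:telescope}
\sum_A\epsilon_A[\Phi(A)]=[F(x',\beta)-F(x',\alpha)]\qquad\text{in }V_d.
\end{equation}
Indeed, the sum is unchanged by refinement, and it telescopes for a cell decomposition. Applying $\iota$ gives the Newton--Leibniz rule
\begin{equation}\label{eq:NL}
[\partial F/\partial x_d]=\iota[F(x',\beta)-F(x',\alpha)].
\end{equation}
\end{rem}

\begin{lem}\label{lem:zylev}
Suppose that $a+z=b+z$ in $S_n$. Then $a+z/N=b+z/N$ for every integer $N\geq1$. If moreover $z\preceq a$ and $z\preceq b$, then $a=b$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:rules}\,i), the scalar $N$ acts as the $N$-fold sum. Induction gives $Na+z=Nb+z$, and we multiply by $1/N$. For the second assertion, choose $N$ with $z/N\le a$ and $z/N\le b$. Adding the respective complements gives $a+a=b+a$ and $a+b=b+b$. Hence $2a=2b$, and so $a=b$.
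\end{proof}

\section{Logarithmic boxes}\label{sec:boxes}

In this section and the next we are in case (an). An element of $K$ is \emph{finite} if it is bounded by a real number, and $\st$ denotes the standard part. A \emph{monomial} is a function $cx^\alpha$ on $K_{>0}^d$, with $c\in K_{>0}$ and $\alpha\in\Q^d$. For $D\subseteq K_{>0}^d$ and $g\geq0$ we put
\[
[D,g]:=[1_D\,g/(x_1\cdots x_d)].
\]

\begin{dfn}
Let $c>0$ and $m_1,\dots,m_d>1$ be in $K$. The \emph{box} with coefficient $c$ and sides $m_i$ is
\[
B(c;m_1,\dots,m_d):=\Bigl[\prod_i(1,m_i),\,c\Bigr]\in S_{d+1}.
\]
Its volume is $c\prod_i\log m_i$. Let $\mathcal B_{d+1}$ be the set of finite sums of boxes.
\end{dfn}

\begin{rem}\label{rem:box}
A box is symmetric in its sides. Displaying only one side, we have
\[
B(c;mm')=B(c;m)+B(c;m'),\qquad B(c;m^q)=B(qc;m)\quad(q\in\Q_{>0}).
\]
If $m$ is finite, then $\log$ is definable on $[1,m]$, and $B(c;m)=B(c\log m;\mathrm e)$, where $\mathrm e=\exp1$. Likewise, applying $\iota$ to a box adds a side equal to $\mathrm e$. All these identities follow from Lemma~\ref{lem:rules}.
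\end{rem}

\begin{thm}\label{thm:boxes}
For every $a\in S_n$ there are $p,q\in\mathcal B_n$ such that $a+q=p$ and $p\preceq a$.
\end{thm}

The proof requires two lemmas. The first comes from the preparation theorem (\cite{LR}; see also \cite[\S3]{CM}).

\begin{fact}\label{fact:prep}
Given finitely many subanalytic functions of $(x,y)\in\R^l\times\R$, there is a cell decomposition with the following property. On each cell that is not a graph over $x$, there is a subanalytic $\theta(x)\neq y$ such that each function is either zero or of the form
\[
A(x)\,|y-\theta|^r\,U\bigl(A_1(x)|y-\theta|^{r_1},\dots,A_s(x)|y-\theta|^{r_s}\bigr).
\]
Here $A,A_j$ are subanalytic, the exponents are rational, the arguments of $U$ are bounded, and $U$ is analytic and positive near the closure of their range.
\end{fact}

\begin{lem}\label{lem:prep}
Let $d\geq1$. Every element of $S_{d+1}$ is a finite sum of classes $[D,g]$ such that:
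\begin{enumerate}
\item[i)] $g=\mu\cdot U(b,\phi_1,\dots,\phi_s)$, where $\mu$ is a monomial, the $\phi_j$ are non-constant monomials, and $b$ is a tuple from $K$;
\item[ii)] $(b,\phi)$ maps $D$ into the $K$-points of a compact real subanalytic set $L$, near which $U$ is analytic and positive;
\item[iii)] for all sufficiently small real $\epsilon>0$, $D$ contains
\[
\Delta_\epsilon:=\{x\in K_{>0}^d:\phi_j(x)<\epsilon\text{ for all }j\}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Write the element as $[f]$, and regard the parameters of $f$ as additional variables, so that Fact~\ref{fact:prep} applies in $K$. Prepare $f$ with respect to $x_d$, and replace $x_d$ by $|x_d-\theta|$. This substitution has Jacobian $\pm1$. Next prepare the coefficients $A,A_j$ and the new walls of the cell with respect to $x_{d-1}$, and continue down to $x_1$.

The analytic factors lie between positive real constants. Therefore, a prepared function is bounded by a real constant only if its monomial is. Composing the analytic functions gives i) and ii).

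The resulting cell is given by inequalities $\alpha_i<x_i<\beta_i$. Each wall is $0$, $+\infty$, or within a real factor of a monomial $\tilde\alpha_i$ or $\tilde\beta_i$ in $x_1,\dots,x_{i-1}$. Add the corresponding monomials $\tilde\alpha_i/x_i$ and $x_i/\tilde\beta_i$ to the list $\phi$; they are bounded on $D$ by a real constant. Then iii) follows by checking the inequalities in order of increasing $i$.
\end{proof}

\begin{lem}\label{lem:polytope}
Let $\Delta\subseteq[M^{-1},M]^d$, with $M\in K$, be defined by finitely many strict inequalities between monomials. Then $[\Delta,1]\in\mathcal B_{d+1}$.
\end{lem}
\begin{proof}
We show, by induction on $l\le d$, that $[E,1]\in\mathcal B_{d+1}$ whenever
\[
E=\{(x,y):x\in\Delta,\ 1<y_i<\lambda_i(x)\text{ for }i=1,\dots,d-l\}.
\]
Here $\Delta\subseteq K_{>0}^l$ is as in the statement, and the $\lambda_i$ are monomials greater than $1$ on $\Delta$. For $l=0$ this is a box.

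Let $l>0$. Solving the inequalities for $x_l$ and partitioning, we may assume
\[
\Delta=\{x'\in\Delta',\ \alpha(x')<x_l<\beta(x')\},
\]
where $\alpha,\beta$ are monomials and $\Delta'$ is of the same kind. Each $\lambda_i$ is a monomial $\geq1$ in $x'$ times a non-negative rational power of either $x_l/\alpha$ or $\beta/x_l$. Apply the first two identities of Remark~\ref{rem:box} in the fibres over $x$. They reduce us to the case where $r$ of the $\lambda_i$ equal $x_l/\alpha$, $s$ of them equal $\beta/x_l$, and the others do not depend on $x_l$.

Rescale the first $r$ variables to range over $(\alpha,x_l)$, and the next $s$ to range over $(x_l,\beta)$. The possible orders of the coordinates cut $(\alpha,\beta)^{r+s+1}$ into $(r+s+1)!$ pieces, which are exchanged by permutations. Our set consists of $r!\,s!$ of them. Hence $[E,1]$ is $r!\,s!/(r+s+1)!$ times the class of a set of the same form over $\Delta'$, with $r+s+1$ new monomials equal to $\beta/\alpha$.
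\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boxes}]
Call $a$ \emph{good} if the conclusion holds for it. Sums of good elements are good. So are their images under $\iota$, by Remark~\ref{rem:box}.

\begin{claim}\label{cl:difference}
If $a+a_1=a_2$, where $a_1,a_2$ are good and $a_2\preceq a$, then $a$ is good.
\end{claim}
Write $a_i+q_i=p_i\preceq a_i$. Then $a+(p_1+q_2)=p_2+q_1$, and $p_2+q_1\preceq a_2\preceq a$.

\medskip
We use induction on $n=d+1$. Every non-zero element of $S_1$ is an interval, hence a box. Let $d\geq1$. By Lemma~\ref{lem:rules}\,iii) and the inductive hypothesis, $[f]$ is good whenever $f$ has, piecewise, a definable primitive in one of the variables. We may assume that $a=[D,g]$ is as in Lemma~\ref{lem:prep}.

\begin{claim}\label{cl:outer}
$[D\setminus\Delta_\epsilon,g]$ is good for every real $\epsilon>0$.
\end{claim}
It suffices to treat a piece on which some $\phi_j\geq\epsilon$. A monomial change of coordinates multiplies $dx/(x_1\cdots x_d)$ by a constant, so we may assume $\phi_j=x_1$. Then $x_1$ lies between two positive real constants, and
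\[
g/(x_1\cdots x_d)=\mu'\cdot W(x_1,b,\phi'),
\]
where $\mu'$ and the entries of $\phi'$ are monomials in $x_2,\dots,x_d$. The arguments of $W$ range in a compact real set near which $W$ is analytic. Cover that set by finitely many small cubes. On each of them $W$ has a restricted analytic primitive in its first argument, and the claim follows.

\medskip
If some $\Delta_\epsilon$ is empty, we are done. Otherwise $(\st b,0)\in L$. Choose $\epsilon$ such that $\Delta:=\Delta_\epsilon\subseteq D$ and the Taylor series of $U$ at $(\st b,0)$ converges absolutely to $U$ on the cube of radius $2\epsilon$. We split this series according to exponents, as in \cite{CLR,CM}. Write
\[
U(b,\phi)=\sum_\nu u_\nu(b)\phi^\nu,
\]
and let $\gamma(\nu)\in\Q^d$ be the exponent of the monomial $\mu\phi^\nu$. These exponents have a common denominator, so their non-zero coordinates are bounded away from $0$.

Let $I_0:=\{\nu:\gamma(\nu)=0\}$. For $1\le i\le d$, let $I_i$ be the set of $\nu$ for which the first non-zero coordinate of $\gamma(\nu)$ is the $i$th. Put
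\[
g_i:=\mu\sum_{\nu\in I_i}u_\nu(b)\phi^\nu\quad(i\geq0),\qquad
G_i:=\mu\sum_{\nu\in I_i}\frac{u_\nu(b)}{\gamma_i(\nu)}\phi^\nu\quad(i\geq1).
\]
Each sum is a restricted analytic function of $(b,\phi)$, so these functions are definable on $\Delta$. By transfer from $\R$, we have
\[
g=\sum_{i=0}^d g_i,\qquad |g_i|\le Ng,\qquad x_i\frac{\partial G_i}{\partial x_i}=g_i\quad(i\geq1)
\]
for some $N\in\mathbb N$, and $g_0$ is constant.

For $i\geq1$, the classes $[\Delta,g_i^\pm]$ are good, because their integrands have definable primitives. If $g_0\ne0$, then $1_\Delta/(x_1\cdots x_d)$ is summable. An open convex polyhedron of finite volume is bounded. Transferring this fact and applying it to $\log\Delta$, we see that Lemma~\ref{lem:polytope} applies to $\Delta$. Thus $[\Delta,g_0^\pm]$ are good as well. Finally,
\[
[\Delta,g]+\sum_i[\Delta,g_i^-]=\sum_i[\Delta,g_i^+]\preceq[\Delta,g].
\]
Claims~\ref{cl:difference} and~\ref{cl:outer} now show that $a$ is good.
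\end{proof}

\section{Classification of subanalytic sets}\label{sec:an}

\begin{thm}\label{thm:an}
Let $(X_t)_{t\in T}$ and $(Y_t)_{t\in T}$ be subanalytic families of subsets of $\R^n$, with $\vol X_t=\vol Y_t<\infty$ for every $t\in T$. Then there is a subanalytic family of maps $(\phi_t)_{t\in T}$ such that $\phi_t$ witnesses $X_t\sim Y_t$ for every $t$.
\end{thm}

We first strengthen Lemma~\ref{lem:zylev}, and then compare sums of boxes. The use of the Vapnik--Chervonenkis property in the next lemma is borrowed from the study of generic sets in \cite{HPP}.

\begin{lem}\label{lem:net}
Let $B$ be a box, and let $A$ be a definable subset of the set representing it. If $\vol A\geq\delta\vol B$ for some real $\delta>0$, then $B\preceq[A]$.
\end{lem}
\begin{proof}
Let $B=B(c;m_1,\dots,m_d)$, and use the coordinates $x_1,\dots,x_d$ and $yx_1\cdots x_d/c$. Up to its boundary, the representing set becomes
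\[
G=\prod_i[1,m_i)\times[0,1).
\]
This is a definable abelian group, under multiplication modulo $m_i$ and addition modulo $1$. We write it additively. Translations and inversion preserve volume.

Suppose first that all parameters are real. The sets $g-A$, for $g\in G$, have VC dimension bounded in terms of the formula defining $A$ \cite[Ch.~5]{vdD}. By the $\epsilon$-net theorem \cite{HaW}, the members of measure at least $\delta$ of such a family, in a probability space, are all met by a set of $N$ points. The number $N$ depends only on $\delta$ and on the VC dimension. Therefore $N$ translates of $A$ cover $G$.

By transfer, the same holds in $\sR$. The conclusion is first order, so it holds in $K$, and $B\le N[A]$.
\end{proof}

\begin{lem}[Cancellation]\label{lem:cancel}
If $a+z=b+z$ in $S_n$ and $z\preceq a+b$, then $a=b$.
\end{lem}
\begin{proof}
By symmetry and Lemma~\ref{lem:zylev}, it suffices to prove $b\preceq a$. Theorem~\ref{thm:boxes} gives a sum of boxes $p=B_1+\dots+B_r$ with $b\le p\preceq b$. For every $N$ we have $b\le a+z/N$. Hence there is $M\in\mathbb N$ such that
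\begin{equation}\label{eq:small}
p\le Ma+\epsilon p\qquad\text{for every }\epsilon\in\Q_{>0}.
\end{equation}

Suppose that some $B_i\not\preceq a$. Among such boxes choose one that is maximal for $\preceq$, say $B_1$. Then $B_1\preceq B_i$ implies $B_i\preceq B_1$. So there is $M'\in\mathbb N$ such that $\vol B_i\le M'\vol B_1$ whenever $B_1\preceq B_i$.

Take $\epsilon$ with $\epsilon M'<1/(r+1)$. By \eqref{eq:small}, the set representing $B_1$ has a partition $A_0,\dots,A_r$ with $[A_0]\le Ma$ and $[A_i]\le\epsilon B_i$ for $i\geq1$. Some $A_i$ has volume at least $\vol B_1/(r+1)$, and Lemma~\ref{lem:net} gives $B_1\preceq[A_i]$. Thus $i\ne0$ and $B_1\preceq B_i$. But then $\vol A_i\le\epsilon M'\vol B_1$, a contradiction.
\end{proof}

For $x,y\in K_{>0}$, write $x\asymp y$ if $x/y$ and $y/x$ are finite. The value group $K_{>0}/{\asymp}$ is a $\Q$-vector space. A tuple $m=(m_1,\dots,m_j)$ of positive infinite elements is \emph{independent} if its image in the value group is linearly independent.

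\begin{lem}\label{lem:basis}
Given finitely many elements of $\mathcal B_{d+1}$, there is an independent tuple $m$ such that each of them has the form
\[
\sum_{|\beta|\le d}c_\beta B_\beta,\qquad c_\beta\in K_{\geq0}.
\]
Here $B_\beta$ is the box with coefficient $1$, with $\beta_i$ sides equal to $m_i$ for each $i$, and with all remaining sides equal to $\mathrm e$.
\end{lem}
\begin{proof}
Choose an independent tuple $w$, of length $j$, such that each infinite side that occurs is $\asymp w^\gamma$ for some $\gamma\in\Q^j$. Let $C\subseteq\R_{\geq0}^j$ be the cone defined by the corresponding inequalities $\gamma\cdot u\geq0$. The point $\log w$ lies in ${}^*C$, and on no rational hyperplane.

Subdivide $C$ into rational simplicial cones. Then $\log w$ lies in the interior of one of them, say $\{\nu_i\cdot u\geq0,\ i=1,\dots,j\}$. The elements $m_i:=w^{\nu_i}$ form an independent tuple, and each $\gamma$ is a non-negative rational combination of the $\nu_i$.

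After dividing the $m_i$ by a large real number, every side is therefore of the form $hm^\rho$, with $\rho\in\Q_{\geq0}^j$ and $h\geq1$ finite. Expand the boxes using Remark~\ref{rem:box}.
\end{proof}

Let $t$ be a tuple from $\sR$, and let $K=\R\langle t\rangle$ be its definable closure in ${}^*\Ran$. Every $c\in K$ is the value at $t$ of a subanalytic function, which we denote by $c(s)$. We say that a property of real parameters $s$ holds \emph{around $t$} if it holds on a subanalytic set $T'$ with $t\in{}^*T'$.

\begin{lem}\label{lem:logs}
Let $m$ be an independent tuple from $K=\R\langle t\rangle$, and let $c_\beta$ be finitely many elements of $K$. If
\begin{equation}\label{eq:logs}
\sum_\beta c_\beta(s)\,(\log m(s))^\beta=0
\end{equation}
around $t$, then all the $c_\beta$ are $0$.
\end{lem}
\begin{proof}
Suppose not, and omit the zero coefficients. After extending $m$ to a longer independent tuple, we can write
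\begin{equation}\label{eq:leading}
c_\beta=m^{a_\beta}(r_\beta+\epsilon_\beta),\qquad r_\beta\in\R\setminus\{0\},\qquad |\epsilon_\beta|\le m^{-b},\qquad m^b>1,
\end{equation}
with $a_\beta,b\in\Q^j$. (If $K=\R$, the lemma is trivial.) Let $T'$ be a subanalytic set on which \eqref{eq:logs} and \eqref{eq:leading} hold, with $t\in{}^*T'$.

\begin{claim}
The set $\log m(T')$ contains a translate $u_0+C$ of a non-empty open convex cone $C\subseteq\R^j$.
\end{claim}
If $K_0$ is a model of the theory of $\Ran$, the value group of $K_0\langle y\rangle$ is the divisible hull of that of $K_0(y)$ \cite[\S3]{DMM}. By induction, every positive element of $\R\langle m_1,\dots,m_{i-1}\rangle$ is $\asymp$ a product of rational powers of $m_1,\dots,m_{i-1}$. The cut of $m_i$ over this field is thus determined by the order of the values.

It follows that the type of $m$ over $\R$ is implied by $x_i>0$ and the conditions $x^\nu>N$, where $N\in\mathbb N$ and $m^\nu$ is infinite. By compactness, finitely many of these conditions imply $x\in m(T')$. The corresponding inequalities $\nu\cdot u>0$ have the solution $\log m$, and hence a real solution. They define the required cone.

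\medskip
We have $b\cdot u>0$ on $C$. For each exponent $a$ that occurs, let $Q_a(u):=\sum_{a_\beta=a}r_\beta u^\beta$, a non-zero polynomial. Choose $u\in C$ such that the numbers $a\cdot u$ are distinct and no leading homogeneous part of a $Q_a$ vanishes at $u$. Let $a$ maximize $a\cdot u$.

Evaluate \eqref{eq:logs} at points $s$ with $\log m(s)=u_0+\lambda u$, and divide by $m(s)^a$. By \eqref{eq:leading}, $Q_a(u_0+\lambda u)\to0$ as $\lambda\to+\infty$. This is impossible for a non-zero polynomial in $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:an}]
Let $t\in{}^*T$ and $K=\R\langle t\rangle$. Put $a:=[X_t]$ and $b:=[Y_t]$. By Theorem~\ref{thm:boxes}, there are sums of boxes such that
\[
a+q=p\preceq a,\qquad b+q'=p'\preceq b.
\]
By Lemma~\ref{lem:basis}, we can write
\[
p+q'=\sum_\beta c_\beta B_\beta,\qquad p'+q=\sum_\beta c'_\beta B_\beta.
\]
These four equalities are witnessed by definable maps, so they hold around $t$. Taking real volumes and using $\vol X_s=\vol Y_s$, we find that
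\[
\sum_\beta\bigl(c_\beta(s)-c'_\beta(s)\bigr)(\log m(s))^\beta=0
\]
around $t$. By Lemma~\ref{lem:logs}, $c_\beta=c'_\beta$ for every $\beta$, and so $p+q'=p'+q$.

With $z:=q+q'$, this says that $a+z=b+z$. Since $z\preceq a+b$, Lemma~\ref{lem:cancel} gives $a=b$. A map witnessing this equality belongs to a subanalytic family which witnesses $X_s\sim Y_s$ around $t$. By saturation, finitely many of the resulting parameter sets cover $T$. Make them disjoint and combine the families.
\end{proof}

\begin{rem}
Let $t$ be a tuple in any model of the theory of $\Ran$, and let $X_t,Y_t$ be bounded. By the theorem, $X_t\sim Y_t$ in that model if and only if the real volumes of $X_s$ and $Y_s$ agree on some subanalytic set in the type of $t$. In particular, such an agreement forces every measure invariant under $\sim$, whatever its values, to agree on $X_t$ and $Y_t$.
\end{rem}

\section{Semialgebraic sets in the plane}\label{sec:plane}

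In this section and the next we are in case (sa), and we identify definable sets with their extensions to $\R$. Nash manifolds, charts and maps are understood to be defined over $K$. A Nash map on a closed cube or simplex is one that is Nash on a neighborhood of it.

\begin{thm}\label{thm:plane}
Let $K=\Ralg$. If $X,Y\subseteq K^2$ are semialgebraic and have the same finite area, then $X\sim Y$.
\end{thm}

We begin with two lemmas that hold for every $K$ in case (sa). The reduction to bounded sets in the first is the one used in \cite{V}.

\begin{lem}\label{lem:bounded}
Every element of $S_n$ is the class of a bounded set, and $S_n\to V_n$ is injective.
\end{lem}
\begin{proof}
Let $f>0$ be summable and Nash on an open cell. By resolution of singularities, the Zariski closure of its graph has a smooth projective model $Z$, with a normal crossings divisor $E$, satisfying two conditions. First, $E$ contains the zeros and poles of $f\,dx$. Second, up to a set of smaller dimension, the graph is a union of components of $Z(\R)\setminus E$.

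Near a point of its closure, this union consists of orthants in local coordinates, and $f\,dx$ is a unit times a monomial form. Summability forces the integer exponents to be non-negative. By compactness and Lemma~\ref{lem:rules}, $[f]$ is a finite sum of classes of bounded functions with bounded support.

Now let $a+z=b+z$. Then $\vol a=\vol b$. If this volume is $0$, then $a=b=0$. Otherwise both sets contain a cube. Since $K$ is archimedean and $z$ is the class of a bounded set, $z\preceq a$ and $z\preceq b$. Apply Lemma~\ref{lem:zylev}.
\end{proof}

\begin{lem}\label{lem:homotopy}
Let $\lambda$ be a closed Nash $1$-form on a Nash manifold $M$. For a piecewise Nash path $c\colon[0,1]\to M$, put $I(c):=[\lambda(c')]\in V_2$. Then $I(c)$ depends only on the homotopy class of $c$ with fixed endpoints.
\end{lem}
\begin{proof}
Let $P\,ds+Q\,dt$ be a closed Nash form on $[0,1]^2$, and put $J:=\partial P/\partial t=\partial Q/\partial s$. The maps $\Phi=(s,P)$ and $\Psi=(t,Q)$ both have absolute Jacobian $|J|$. Partition the square into pieces $A$ on which $J$ has constant sign, and on which both maps are injective if $J\neq0$. Then $\Phi(A)\sim\Psi(A)$. Applying \eqref{eq:telescope} to each map gives
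\begin{equation}\label{eq:square}
[P(s,1)-P(s,0)]=[Q(1,t)-Q(0,t)]\qquad\text{in }V_2.
\end{equation}

By Lemma~\ref{lem:rules}, $I$ is additive under concatenation and changes sign under reversal. Let $c$ be a Nash path in a convex chart, and let $p$ be a $K$-point of that chart. Apply \eqref{eq:square} to the pull-back of $\lambda$ by $(s,t)\mapsto(1-s)p+sc(t)$. We obtain
\[
I(c)=I([p,c(1)])-I([p,c(0)]).
\]
Hence $I$ vanishes on piecewise Nash loops in a convex chart.

Given a continuous homotopy, subdivide its square finely. Move the interior vertices to nearby $K$-points, and join them by short Nash paths. This expresses the difference of the two given paths as a sum of such loops.
\end{proof}

The arithmetic input is W\"ustholz's analytic subgroup theorem \cite{Wu}, in the form given in \cite[Ch.~6]{HW}.

\begin{fact}\label{fact:AST}
Let $G$ be a connected commutative algebraic group over $\overline\Q$, and let $u\in\operatorname{Lie}(G)_\C$ satisfy $\exp u\in G(\overline\Q)$. The smallest subspace of $\operatorname{Lie}(G)$ defined over $\overline\Q$ whose complexification contains $u$ is the Lie algebra of an algebraic subgroup defined over $\overline\Q$.
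\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
By Lemma~\ref{lem:bounded}, we may assume that $X$ and $Y$ are bounded, and it suffices to show $[X]=[Y]$ in $V_2$. The difference is the class of a bounded semialgebraic function on a bounded interval. Subdivide the interval and make substitutions $x=x_0\pm rs^N$, with $r\in K$. By Puiseux's theorem and Lemma~\ref{lem:rules}, we get
\[
[X]-[Y]=[f],\qquad f\text{ Nash on }[0,1],\qquad \int_0^1f=0.
\]

Assume $f\neq0$. Let $C$ be the smooth projective model, over $\overline\Q$, of the Zariski closure of the graph of $f$. The graph lifts to a Nash path $\sigma$ in $C(\C)$ that avoids the poles of $\omega=y\,dx$. Let $G$ be the generalized Jacobian of $C$ whose modulus is the polar divisor of $\omega$, and let $j$ be the canonical morphism to $G$ from the complement of the poles. Then $\omega=j^*\eta$ for an invariant form $\eta$ defined over $\overline\Q$ \cite[Ch.~V, no.~10]{Se}.

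After a translation, $c:=j\circ\sigma$ starts at $0$ and ends in $G(\overline\Q)$. Lift $c$ through the exponential map to a path from $0$ to $u\in\operatorname{Lie}(G)_\C$. Then $\eta(u)=\int_0^1f=0$. By Fact~\ref{fact:AST}, there is an algebraic subgroup $H$, defined over $\overline\Q$, such that $u\in\operatorname{Lie}(H)_\C$ and $\eta|_H=0$.

The path $c$ is homotopic, with fixed endpoints, to $s\mapsto\exp(su)$. It is therefore homotopic to a piecewise Nash path $c_1$ in $H(\C)$. The form $\lambda:=\operatorname{Re}\eta$ is Nash on $G(\C)$, and it is closed because $G$ is commutative. Lemma~\ref{lem:homotopy} gives $[f]=I(c)=I(c_1)=0$.
\end{proof}

\section{Formal periods}\label{sec:periods}

Let $\overline K:=K(i)\subseteq\C$. Let $V$ be the direct limit of the $V_n$ under $\iota$, and put $\overline V:=V\otimes_K\overline K$. Varieties are quasi-projective.

\begin{dfn}[{\cite[\S13.1]{HM}}]
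The space $\Per$ of \emph{effective formal periods} over $\overline K$ is generated by symbols $(Z,E,\omega,\gamma)$. Here $Z$ is a variety over $\overline K$, $E$ is a closed subvariety, $\omega\in H^d_{\mathrm{dR}}(Z,E)$, and $\gamma\in H_d(Z(\C),E(\C);\Q)$. The relations are $\overline K$-linearity in $\omega$, $\Q$-linearity in $\gamma$, and
\begin{align*}
(Z,E,h^*\omega,\gamma)&=(Z',E',\omega,h_*\gamma)&&\text{for }h\colon(Z,E)\to(Z',E'),\\
(Z,E,\delta\omega,\gamma)&=(E,F,\omega,\partial\gamma)&&\text{for }F\subseteq E\subseteq Z.
\end{align*}
\end{dfn}

We use the description of de Rham cohomology by $h$-differential forms \cite[\S3.2]{HM}. Such a form vanishes if it vanishes on a dense smooth open subset. A closed $d$-form on $Z$ whose restriction to $E$ vanishes defines a class in $H^d_{\mathrm{dR}}(Z,E)$, functorially. The condition on $E$ is automatic if $\dim E<d$.

For a bounded definable $X\subseteq K^n$, choose a hypersurface $D$ containing its boundary. Let $\gamma_X$ be the class of $X$ relative to $D$, with the standard orientation, and put
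\[
\m(X):=(\A^n,D,dx_1\wedge\dots\wedge dx_n,\gamma_X).
\]
By functoriality and linearity, $\m(X)$ is independent of $D$ and additive in $X$.

\begin{thm}\label{thm:periods}
The map $\m$ induces an isomorphism $\overline V\to\Per$. For bounded definable sets $X,Y\subseteq K^n$, we have $\m(X)=\m(Y)$ if and only if $X\times(0,1)^r\sim Y\times(0,1)^r$ for some $r$.
\end{thm}

We obtain the inverse of $\m$ by integrating with values in $\overline V$. For a bounded definable function $g$ on a bounded subset of $K^d$, write
\[
\langle g\rangle:=(\Gamma,E,y\,dx_1\wedge\dots\wedge dx_d,\gamma).
\]
Here $\gamma$ is the oriented graph of $g$, $\Gamma$ is its Zariski closure, and $E$ is any subvariety of dimension less than $d$ containing the boundary of $\gamma$.

\begin{lem}\label{lem:m}
The map $\m$ induces a $K$-linear map $V\to\Per$, and $\m[g]=\langle g\rangle$.
\end{lem}
\begin{proof}
Let $\phi\colon X\to Y$ be a Nash diffeomorphism between bounded open sets, with constant Jacobian $\epsilon=\pm1$. Let $Z$ be the Zariski closure of its graph, and let $E$ be that of the frontier of the graph. Choose the hypersurfaces for $X$ and $Y$ to contain the projections of $E$.

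The two projections send the class of the graph to $\gamma_X$ and $\epsilon\gamma_Y$. The pull-backs to $Z$ of the two volume forms also differ by the factor $\epsilon$. Hence $\m(X)=\m(Y)$. By additivity and Lemma~\ref{lem:bounded}, $\m$ is defined on each $V_n$.

To prove the formula, we may assume that $g$ is positive and Nash on an open cell. Apply the boundary relation to the region under its graph and to the form $y\,dx_1\wedge\dots\wedge dx_d$. This form vanishes on $\{y=0\}$ and on the Zariski closure of the vertical part of the boundary. What remains is $\langle g\rangle$. Taking $g=1_X$ shows that $\m$ is compatible with $\iota$, and rescaling $y$ shows that it is $K$-linear.
\end{proof}

\begin{rem}\label{rem:chains}
Let $M$ be a Nash manifold, and let $N$ be a closed subset that is a finite union of linear subspaces in suitable local Nash charts. Then Nash singular simplices compute $H_*(M,N;\Q)$. The usual proof for smooth simplices applies: it uses only barycentric subdivision and linear contractions in charts, and these can be taken over $K$.
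\end{rem}

Let $Z$ be smooth, let $\omega$ be a regular $d$-form on $Z$, and let $\sigma$ be a Nash $d$-simplex in $Z(\C)$. Write $\sigma^*\omega=(g_1+ig_2)\,dx$, with $g_1,g_2$ real, and set
\[
I(\omega,\sigma):=[g_1]+i[g_2]\in\overline V.
\]
We extend $I$ linearly to chains.

\begin{lem}\label{lem:I}
There is a $\overline K$-linear map $I\colon\Per\to\overline V$ with the following property. Suppose that $Z$ is smooth, $E$ is a simple normal crossings divisor, $\omega$ is a closed form vanishing on $E$, and $\gamma$ is a relative Nash cycle. Then $I(Z,E,\omega,\gamma)=I(\omega,\gamma)$.
\end{lem}
\begin{proof}
Stokes' formula on a simplex follows from \eqref{eq:NL}, linearity, and affine changes of variables. Thus $I(d\omega,\sigma)=I(\omega,\partial\sigma)$. We have therefore defined a morphism from $\Omega^\bullet(Z)$ to the complex of Nash cochains on $Z(\C)$ with values in $\overline V$, natural in the smooth variety $Z$. By Remark~\ref{rem:chains}, the target computes singular cohomology.

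We extend this morphism to pairs as one does for ordinary integration (compare \cite[Ch.~5]{HM}). The de Rham cohomology of a pair is computed by forms on compatible smooth affine $h$-hypercoverings. These hypercoverings also compute singular cohomology with coefficients in any $\Q$-vector space. Passing to total complexes and cones gives natural maps
\[
H^d_{\mathrm{dR}}(Z,E)\longrightarrow\operatorname{Hom}_\Q\bigl(H_d(Z(\C),E(\C);\Q),\overline V\bigr),
\]
compatible with the connecting homomorphisms. Hence all the relations of $\Per$ are respected.

For the last assertion, resolve $E$ by the intersections of its components. The class of $\omega$ is then represented by $\omega$ on $Z$ and by $0$ on every intersection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periods}]
We first show that $I\circ\m$ is the identity. Let $X$ and $D$ be as in the definition of $\m$, with $D$ defined over $K$. Take a resolution $\pi\colon Z\to\A^n$ over $K$ that is an isomorphism outside $D$, with $E:=\pi^{-1}(D)$ a simple normal crossings divisor.

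Since $\pi$ is proper, the lift of $X\setminus D$ defines a class in $H_n(Z(\R),E(\R);\Q)$. By Remark~\ref{rem:chains}, it is represented by a Nash chain $\gamma=\sum n_\sigma\sigma$ in $Z(\R)$. Then
\[
I(\m(X))=I(\pi^*dx,\gamma)=\sum_\sigma n_\sigma[\det D(\pi\circ\sigma)].
\]
Partition each simplex into pieces on which $\pi\circ\sigma$ is injective or has zero Jacobian, and change variables. The sum becomes the class of the local degree of $\pi_*\gamma$, viewed as a function on $K^n$. Outside a set of smaller dimension, this function is $1_X$. Thus $I(\m(X))=[X]$ in $V$.

It remains to prove surjectivity.

\begin{claim}
Every symbol equals one in which $Z$ is smooth and affine and $E$ is a simple normal crossings divisor.
\end{claim}
By Jouanolou's device, a quasi-projective variety is the base of a bundle of affine spaces with affine total space. Pulling back to this bundle does not change relative cohomology. We may therefore assume that $Z$ is closed in $\A^N$. In $\A^{N+1}$ put
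\[
F:=(E\times\A^1)\cup(\A^N\times\{1\}),\qquad E':=(Z\times\{0\})\cup F.
\]
Since $F$ is contractible, excision and the connecting map give
\[
H^d(Z,E)\cong H^d(E',F)\cong H^{d+1}(\A^{N+1},E').
\]
Now take a log resolution of $(\A^{N+1},E')$ that is an isomorphism outside $E'$, and use Jouanolou's device again. Each step is an isomorphism in both cohomology theories and is covered by the relations of $\Per$. This proves the claim.

\medskip
For such a pair, relative de Rham cohomology is computed by the global forms whose restrictions to the components of $E$ vanish. So we may assume that $\omega$ is a closed $d$-form of this kind, and that $\gamma=\sum n_\sigma\sigma$ is a Nash chain.

Let $E_1$ be the union of $E$ and the Zariski closures of the images of all proper faces of the $\sigma$. The added varieties have dimension less than $d$, so $\omega$ vanishes on $E_1$. Hence
\[
(Z,E,\omega,\gamma)=\sum_\sigma n_\sigma(Z,E_1,\omega,\sigma).
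\]
Fix $\sigma$, and write $\sigma^*\omega=(g_1+ig_2)\,dx$. On the Zariski closure of the graph of $(\sigma,g_1,g_2)$ in $\A^d\times Z\times\A^2$, the pull-back of $\omega$ equals $y_1\,dx+iy_2\,dx$. Functoriality for the projections, followed by Lemma~\ref{lem:m}, gives
\[
(Z,E_1,\omega,\sigma)=\langle g_1\rangle+i\langle g_2\rangle=\m[g_1]+i\,\m[g_2].
\]
Thus $\m$ is an isomorphism.

Finally, $[X]=[Y]$ in $V$ means that $\iota^r[X]=\iota^r[Y]$ in some $V_{n+r}$. By Lemma~\ref{lem:bounded}, the same equality then holds in $S_{n+r}$.
\end{proof}

The rules of \cite{KZ} are additivity, change of variables, and the Newton--Leibniz formula. We take them for absolutely convergent integrals of semialgebraic functions, with the third rule as in Remark~\ref{rem:NL}.

\begin{cor}\label{cor:KZ}
For $K=\Ralg$, the following are equivalent.
\begin{enumerate}
\item[i)] Every equality between such integrals follows from the three rules.
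\item[ii)] If $X,Y\subseteq K^n$ are bounded and $\vol X=\vol Y$, then $X\times(0,1)^r\sim Y\times(0,1)^r$ for some $r$.
\item[iii)] The evaluation map $\Per\to\C$ is injective.
\end{enumerate}
\end{cor}
\begin{proof}
The three rules hold in $V$, by \S\ref{sec:semigroup}. Conversely, they imply the relations defining $V$, and they identify the integral of a non-negative function with the volume under its graph. Hence $V$ is the group of integrals modulo the rules. By Lemma~\ref{lem:bounded} and Theorem~\ref{thm:periods}, each of the three statements says that $\vol\colon V\to\R$ is injective.
\end{proof}

\section{Further consequences and Hausdorff measure}

\begin{cor}
In Theorems~\ref{thm:an} and~\ref{thm:plane}, assume that the volumes are positive. The maps can be chosen to extend to definable bijections between the entire sets if and only if the o-minimal Euler characteristics agree.
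\end{cor}
\begin{proof}
Two definable sets are in definable bijection if and only if they have the same dimension and Euler characteristic \cite[Ch.~8]{vdD}. This gives necessity. Conversely, delete an $(n-1)$-dimensional cell from the domain of an equidecomposition. The complements of the domain and of the image now have dimension $n-1$ and equal Euler characteristics, so they are in definable bijection. Uniformity in families follows by compactness.
\end{proof}

\begin{cor}\label{cor:hausdorff}
Let $(X_t)$ and $(Y_t)$ be subanalytic families of sets of dimension at most $e$, with $\mathcal H^e(X_t)=\mathcal H^e(Y_t)<\infty$ for every $t$. Then, outside sets of dimension at most $e$, there is a subanalytic family of bijections $X_t\times(0,1)\to Y_t\times(0,1)$ preserving $\mathcal H^{e+1}$.
\end{cor}
\begin{proof}
Up to smaller dimension, partition the sets into graphs $F(U)$ over open subsets of coordinate $e$-planes. As in \cite{FV}, $\mathcal H^e$ has density $J_eF=\sqrt{\det(DF^{\mathsf T}DF)}$ on such a graph. The map $(F(x),s)\mapsto(x,sJ_eF(x))$ carries $\mathcal H^{e+1}$ to Lebesgue measure. Stack the images using Lemma~\ref{lem:rules}, and apply Theorem~\ref{thm:an}.
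\end{proof}

\begin{example}
The factor $(0,1)$ cannot be removed from Corollary~\ref{cor:hausdorff}. Let $C_t$ and $C'_t$ be the arcs parametrized, for $0<x<t$, by $(x^2/2,x)$ and $(-2x^2,\frac83x^{3/2})$. Their speeds at infinity are
\[
\sqrt{x^2+1}=x+\frac1{2x}+\cdots,\qquad 4\sqrt{x^2+x}=4x+2-\frac1{2x}+\cdots.
\]
The logarithms cancel in the total length, so $C_t\cup C'_t$ has the same length as a subanalytic family of segments. A subanalytic family of length-preserving maps onto these segments would make the length of $C_t$ subanalytic. It is not, since its expansion contains $\frac12\log t$.
\end{example}

\begin{example}
Theorem~\ref{thm:plane} fails for $K=\R$. If the unit disc were semialgebraically equidecomposable with some square, Tarski's principle would give such a square over $\Ralg$, and $\pi$ would be algebraic. The same argument applies after multiplication by a cube. By Theorem~\ref{thm:periods}, $\m$ distinguishes the disc from the square of equal area, and so plays the role of the Dehn invariant.
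\end{example}

\end{document}
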